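\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{ex}[teo]{Example}
\theoremstyle{remark}
\newtheorem{obs}{Remark}
\newtheorem{case}{Case}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\FS}{\operatorname{FS}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\gi}{\mathrm{i}}

\begin{document}

\title{Quivers with potentials and the symplectic type of Milnor fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We apply quivers with potentials to the question of whether a singularity can be recovered from the symplectic topology of its Milnor fibre. Suitable systems of curves on a surface carry a potential that counts triangles. When this potential is non-degenerate, its mutations compute the geometric intersection numbers of the twisted curves. We deduce that the Fukaya--Seidel category is a complete invariant of the topological type of a plane curve singularity. We then prove that two isolated hypersurface singularities of corank at most two, in four or more variables, have symplectomorphic Milnor fibres if and only if their underlying plane curve singularities have the same topological type.
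\end{abstract}

\tableofcontents

\section{Introduction}

Two constructions lie behind this paper. The first is due to D.~Labardini-Fragoso \cite{LF}. He puts a potential on the quiver of a triangulated surface, shows that flips induce the mutations of Derksen--Weyman--Zelevinsky \cite{DWZ}, and uses the boundary of the surface to prove that the resulting quiver with potential (QP) is rigid, hence non-degenerate.

The second is due to P.~Seidel \cite{Se08}. It attaches two triangulated categories to an isolated hypersurface singularity: the Fukaya--Seidel category, which refines the Seifert form, and the Fukaya category of the Milnor fibre, which refines the Milnor lattice. A basic problem is to decide whether these categories, or the symplectic Milnor fibre itself, determine the singularity up to deformations with constant Milnor number.

We use the method of the first construction to solve this problem in corank at most two, in four or more variables. By the splitting lemma, such a singularity has the form
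\[
f(x,y)+z_1^2+\ldots+z_{N-1}^2,\qquad N\geq3,
\]
for a plane curve singularity $f$. Write $V_N(f)$ for its completed Milnor fibre. We prove that \emph{$V_N(f)$ and $V_N(f')$ are symplectomorphic if and only if the Fukaya--Seidel categories of $f$ and $f'$ are equivalent, if and only if $f$ and $f'$ have the same topological type} (Theorems \ref{torelli} and \ref{milnor}). There is no hypothesis on the number of branches or on their Puiseux pairs. For $N=3$ this classifies the Milnor fibres of all isolated compound $A_n$ singularities.

An equivalence of categories places, on the Milnor fibre of $f$, curves that intersect like the vanishing cycles of $f'$. The difficulty is that intersection numbers do not determine a configuration of curves, since they forget the order of the crossings along each curve. This is where the potential enters. Its non-degeneracy keeps the intersection numbers under control along every sequence of mutations. We may therefore mutate until some curve meets only one other, remove that curve, and argue by induction.

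The paper is arranged as follows. Section \ref{background} collects the results we quote. In Section \ref{secQP} we define the QP of a curve system, compare the two kinds of mutation, and prove rigidity for the systems that come from scannable divides. In Section \ref{secfull} we show that the quiver of a positive braid containing a full twist has only one realization that survives all mutations, and that every topological type gives such a quiver. Section \ref{secmain} contains the two main theorems. It ends with topologically equivalent singularities whose Milnor fibres are not symplectomorphic.

Several earlier works are close to this one. The Seifert form determines an irreducible plane curve singularity through its Alexander polynomial, but Du Bois and Michel \cite{DM} showed that this fails for two branches. Balke and Kaenders \cite{BK} recover the topological type from special Dynkin diagrams, which an equivalence of categories need not respect. Evans--Lekili \cite{EL} and Adaloglou--Pasquotto--Zanardini \cite{APZ} distinguish compound Du Val singularities by symplectic cohomology; their computations concern quasihomogeneous singularities. Working on a conjecture of \cite{FPST}, Casals \cite{Ca} extracts the integral monodromy of $f$ from the graded Euler form of the QPs used below, which suffices to recover an irreducible $f$. Our normalization of weights in Section \ref{secmain} parallels his. Mutation of curve systems was introduced by Shende--Treumann--Williams \cite{STW}. The idea of controlling it by a rigid potential belongs to Casals--Gao \cite{CG}, who used it to construct Lagrangian fillings. Section \ref{secQP} is a Floer-theoretic version of their results, suited to curves that are known only through their morphisms.

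\section{Background on quivers with potentials, singularities and Fukaya categories}\label{background}

All categories are linear over $\C$. For a spherical object $X$ we write $T_XY=\Cone(\Hom^*(X,Y)\otimes X\to Y)$. Surfaces are compact, connected and oriented, with non-empty boundary. For oriented simple closed curves $a$ and $b$, we denote by $\gi(a,b)$ and $\langle a,b\rangle$ the geometric and algebraic intersection numbers. The right-handed Dehn twist $\tau_a$ satisfies $[\tau_ab]=[b]+\langle a,b\rangle[a]$.

\subsection{Quivers with potentials}

We follow \cite{DWZ}. A QP $(Q,S)$ is \emph{non-degenerate} if neither it nor any of its iterated mutations has 2-cycles. In that case its QP-mutations induce the ordinary mutations of $Q$. It is \emph{rigid} if, up to cyclic equivalence, all cycles of $Q$ lie in the Jacobian ideal $J(S)$.

\begin{teo}[\cite{DWZ}, Corollary 8.2]\label{dwz}
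A rigid QP whose potential has no quadratic terms is non-degenerate.
\end{teo}

Let $\mathcal D(Q,S)$ be the finite-dimensional derived category of the complete Ginzburg dg algebra of a 2-acyclic QP. It is generated by simple modules $s_i$, which are spherical. We choose conventions so that $\dim\Hom^1(s_i,s_j)$ counts the arrows $i\to j$. For $i\neq j$, the total dimension of $\Hom^*(s_i,s_j)$ is the number of arrows joining $i$ and $j$.

If $S$ is cubic, the endomorphism $A_\infty$-algebra of $\bigoplus s_i$ is formal \cite[Appendix]{KY}. Its cohomology $E(Q,S)$ is a graded symmetric Frobenius algebra. It has a basis formed by the vertices, the arrows, the duals of the arrows and the duals of the vertices, in degrees $0,1,2,3$. The trace of a product of three arrows is the coefficient of that cycle in $S$.

\begin{teo}[\cite{KY}, Section 3]\label{ky}
There is a triangle equivalence $\mathcal D(\mu_k(Q,S))\to\mathcal D(Q,S)$ that sends the $k$-th simple module to a shift of $s_k$. For $j\neq k$, it sends the $j$-th simple module to $T_{s_k}s_j$ if $Q$ has an arrow $k\to j$, and to $s_j$ otherwise.
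\end{teo}

\subsection{Quivers of words}

Let $w$ be a word in letters $\sigma_i$ and $\bar\sigma_i$, $1\leq i<m$. A \emph{brick} in row $i$ is the interval between two consecutive letters of index $i$. The bricks are the vertices of a quiver $Q(w)$, whose arrows are defined as follows. Given a letter $\sigma_i$, let $L$ and $R$ be the bricks that end and begin at it. The letter contributes an arrow $L\to R$, and half-arrows $R\to U\to L$ for each brick $U$ of row $i\pm1$ containing it. A letter $\bar\sigma_i$ contributes the opposite arrows. We omit contributions that involve a missing brick, add up the others, and cancel opposite arrows.

\begin{prop}[\cite{FG}; see also \cite{FPST}, Sections 12 and 13]\label{words}
The mutation class of $Q(w)$ is unchanged by exchanging a barred letter with an adjacent unbarred one, by adding or removing a bar on the first or last letter, and by braid relations among unbarred letters.
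\end{prop}

Call a word \emph{positive} if it has no bars. Write $w\sim w'$ if two positive words are related by braid relations and cyclic rotations. The first two moves of Proposition \ref{words} carry the first letter to the end, so $w\sim w'$ implies that $Q(w)$ and $Q(w')$ are mutation equivalent. We denote the half twist by $\Delta_m$. We shall use Garside's results that positive words representing the same braid differ by braid relations, that $\Delta_m^2=(\sigma_1\cdots\sigma_{m-1})^m$ is central, and that every positive braid is a left factor of a power of $\Delta_m$.

\subsection{Plane curve singularities and divides}

A \emph{plane curve singularity} is a germ $f:(\C^2,0)\to(\C,0)$ with an isolated critical point. A distinguished system of vanishing cycles $(c_1,\ldots,c_n)$ is a basis of the first homology of the Milnor fibre, and the monodromy is $\tau_{c_1}\cdots\tau_{c_n}$. The distinguished systems form one orbit under the \emph{Hurwitz moves} $(c_i,c_{i+1})\mapsto(\tau_{c_i}c_{i+1},c_i)$. The link of $f$ is the binding of the open book defined by the monodromy, so the monodromy determines the topological type. Conversely, germs of the same topological type are joined by a family with constant Milnor number, and their distinguished systems agree up to homeomorphism and Hurwitz moves. See \cite{AGV,LR,Wa}.

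\begin{defi}[cf.\ \cite{CP}, \cite{FPST}]
Let $b$ be a non-empty positive word, and let each of $l$ and $r$ be a product of distinct commuting generators. Draw $m$ horizontal strands, with a node between the $i$-th and $(i+1)$-st strands for each letter $\sigma_i$ of $b$. For each $\sigma_i$ in $l$ (resp.\ $r$), join the left (resp.\ right) ends of these two strands by a U-turn. The resulting plane curve $D$, assumed connected, is a \emph{scannable divide}. Its word is $\beta(D)=l\,b\,r\,b^{\rm rev}$, where $b^{\rm rev}$ is $b$ read backwards.
\end{defi}

The \emph{regions} of $D$ are the bounded components of its complement. They correspond to the bricks of $lbr$. Let $I_0$ and $I_2$ be the sets of regions in odd and even rows, and let $I_1$ be the set of nodes.

Replace each node by a small 4-cycle. We obtain a plane graph $G$, trivalent away from its free ends, whose bounded faces are indexed by $I_0\sqcup I_1\sqcup I_2$. Thicken $G$, with a half twist along each edge, to get a surface $\Sigma(D)$. The counterclockwise boundaries of the bounded faces give simple closed curves $c_v$, which form a basis of $H_1(\Sigma(D);\Z)$. Two of them cross once for each common edge. We orient $\Sigma(D)$ so that every crossing of $c_u$ with $c_v$ is positive when $u\in I_a$ and $v\in I_{a+1}$, with indices modulo 3. Let $C(D)$ be the list of these curves in the order $I_0,I_1,I_2$, and let $Q(D)$ have an arrow $u\to v$ for each such crossing.

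Thus $Q(D)$ is a plane quiver without multiple arrows. Its bounded faces are oriented triangles, one for each vertex of $G$ that lies on three bounded faces of $G$.

\begin{teo}[\cite{AC99}, \cite{GZ}; see also \cite{Ke}, Section 2]\label{acampo}
Suppose that all branches of $f$ are real, and that $D$ is the real locus of a small real deformation having $\delta(f)$ real hyperbolic nodes. Then $(\Sigma(D),C(D))$ is the Milnor fibre of $f$ with a distinguished system of vanishing cycles.
\end{teo}

\begin{lema}\label{dividelemma}
Let $D$ be a scannable divide.
\begin{enumerate}
\item The quivers $Q(D)$ and $Q(\beta(D))$ are mutation equivalent.
\item A braid relation in $b$ changes $(\Sigma(D),C(D))$ by a homeomorphism and Hurwitz moves.
\end{enumerate}
\end{lema}

\begin{proof}
(1) In $lbr$, replace each letter $\sigma_i$ of $b$ by $\sigma_i\bar\sigma_i$ if $i$ is odd, and by $\bar\sigma_i\sigma_i$ if $i$ is even. The quiver of the new word is $Q(D)$: each pair of letters gives the arrows at one node, and half an arrow across each edge of $D$ at that node. Move all barred letters to the right end. Then repeatedly unbar the last letter and move it to the left of the remaining barred ones. The result is $\beta(D)$.

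(2) For any connected divide, $(\Sigma(D),C(D))$ is the fibre, with its vanishing cycles, of a Lefschetz fibration \cite{AC98,Is}. This fibration extends a Morse function with zero set $D$ to a thin neighbourhood of the real disk in $\C^2$. The extension is holomorphic near the critical points and is taken to first order elsewhere. Commuting two letters does not change $D$. A relation of length three is realized by a family of functions that equals $xy(x+y-t)$ on a small disk and does not degenerate elsewhere. Use the holomorphic extension over that disk. The fibrations for $t>0$ and $t<0$ are then two morsifications of one fibration with a $D_4$ point, and any two morsifications of $D_4$ are related by Hurwitz moves.
\end{proof}

\subsection{Fukaya categories}

Let $\Sigma$ be a Liouville surface with a trivialization of its tangent bundle. Let $\W(\Sigma)$ be its derived partially wrapped Fukaya category, with one stop on each boundary component. Graded arcs are objects of $\W(\Sigma)$. So is each graded simple closed curve with non-zero homology class, once it is made exact and given the non-trivial spin structure and a rank one local system. The local system is trivial unless we say otherwise. A grading determines an orientation, which the shift reverses. Homology classes are additive in exact triangles of compact objects. We use the following facts.

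\begin{itemize}
\item[(F1)] For simple closed curves, $\Hom^*(a,a)=H^*(S^1)$, and composition gives a perfect, graded symmetric pairing of degree one between $\Hom^*(a,b)$ and $\Hom^*(b,a)$. If $a$ and $b$ are not isotopic, then $\Hom^*(a,b)$ has dimension $\gi(a,b)$ and Euler characteristic $-\langle a,b\rangle$. Products count immersed triangles with signs \cite[Sections 12 and 13]{Se08}.
\item[(F2)] For a simple closed curve $a$ and a curve or arc $b$, we have $T_ab\cong\tau_ab$ (\cite[Corollary 17.17]{Se08}, \cite{Op}).
\item[(F3)] Isomorphic arcs are isotopic relative to the stops. Let $Y$ be an object generated by closed curves, with non-zero homology class and with $\Hom^*(Y,Y)\cong H^*(S^1)$. Then $Y$ is a graded simple closed curve with a rank one local system (\cite[Theorem 4.3]{HKK}, \cite[Section 4]{AS}).
\end{itemize}

The \emph{directed algebra} of a list of graded curves retains the identities and the Floer complexes from $c_i$ to $c_j$ for $i<j$. The \emph{Fukaya--Seidel category} $\FS(f)$ is the derived category of the directed algebra of a distinguished system. It is invariant under Hurwitz moves \cite{Se08}.

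For a Liouville manifold $V$ with a grading, $\F(V)$ denotes the split-closed derived Fukaya category of closed exact Lagrangian branes, with its $A_\infty$-enhancement. Exact embeddings of Liouville domains of equal dimension induce fully faithful functors.

Let $L_1,\ldots,L_n$ be framed exact Lagrangian spheres in a Liouville domain $M$. Their \emph{suspension} is the total space of the Lefschetz fibration over the disk with central fibre $M$ and vanishing cycles $L_1,\ldots,L_n,L_1,\ldots,L_n$ along $2n$ equally spaced radial segments. It comes with $n$ matching spheres, one over each pair of opposite segments.

\begin{teo}[\cite{Se10}, Section 6]\label{suspension}
The suspension of the Milnor fibre of a singularity $g$, with a distinguished system, is the Milnor fibre of $g+z^2$, with a distinguished system. If $A$ is the directed algebra of a distinguished system of $f$ and $N\geq3$, then the endomorphism $A_\infty$-algebra of the resulting spheres in $V_N(f)$ is the trivial extension $A\oplus A^\vee[-N]$.
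\end{teo}

\begin{teo}[\cite{Se00}, Section 4c, and \cite{Se08}, Proposition 18.17]\label{homogeneous}
Let $g$ be an isolated singularity that is weighted homogeneous of degree one, with weights whose sum is not one. Then a distinguished system of vanishing cycles split-generates the Fukaya category of its Milnor fibre.
\end{teo}

\section{The QP of a curve system}\label{secQP}

\begin{defi}
A \emph{curve system} on $\Sigma$ is a family $C=(c_i)$ of isotopy classes of oriented simple closed curves whose homology classes form part of a basis of $H_1(\Sigma;\Z)$. Its quiver $Q(C)$ has $\langle c_i,c_j\rangle$ arrows $i\to j$ whenever this number is positive. The \emph{mutation} $\mu_kC$ is obtained by replacing $c_j$ with $\tau_{c_k}c_j$ for each $j$ that receives an arrow from $k$, and then reversing $c_k$.

The system is \emph{coherent} if $\gi(c_i,c_j)=|\langle c_i,c_j\rangle|$ for all $i,j$. It is \emph{totally coherent} if it and all its iterated mutations are coherent.
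\end{defi}

The formula for $[\tau_ab]$ gives $Q(\mu_kC)=\mu_kQ(C)$. Mutation commutes with restriction to a subset of the curves, so subsystems of totally coherent systems are totally coherent.

Call $C$ \emph{tripartite} if it is coherent and its index set is partitioned into $I_0,I_1,I_2$ so that every arrow goes from some $I_a$ to $I_{a+1}$. The condition on homology classes allows us to trivialize the tangent bundle so that all the curves have winding number zero. Grade them compatibly with their orientations. By (F1), $\Hom^*(c_i,c_j)$ is purely odd if there are arrows $i\to j$, and purely even if there are arrows $j\to i$. In the first case we identify the arrows with a basis of this space.

\begin{defi}
The potential $S(C)$ of a tripartite system is the sum of the 3-cycles of $Q(C)$, taken up to rotation, each weighted by the trace of the product of its three arrows.
\end{defi}

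By duality, $S(C)$ records exactly the products
\[
\Hom^*(c_j,c_k)\otimes\Hom^*(c_i,c_j)\to\Hom^*(c_i,c_k),\qquad (i,j,k)\in I_0\times I_1\times I_2.
\]
Its right-equivalence class is therefore determined by the directed algebra of $C$, listed in the order $I_0,I_1,I_2$.

\begin{ex}
Three curves of classes $(1,0)$, $(0,1)$, $(-1,-1)$ cut a torus into a hexagon and two triangles, and their quiver is a 3-cycle $abc$. Remove a disk from the hexagon and from one triangle. Then $S(C)=\pm abc$, and a mutation gives a chain of three curves. If we also remove a disk from the other triangle, then $S(C)=0$, and a mutation gives two curves with geometric intersection number 2 and algebraic intersection number 0.
\end{ex}

\begin{teo}\label{mutation}
If $C$ is tripartite and $(Q(C),S(C))$ is non-degenerate, then $C$ is totally coherent.
\end{teo}

\begin{proof}
Write $(Q,S)=(Q(C),S(C))$. Let $B$ be a minimal, strictly unital model of the endomorphism $A_\infty$-algebra of the curves, with operations $m_d$.

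We first compute $m_2$. The product of two arrows is given by $S$. The product of an arrow and a dual arrow joins two vertices of the same part, so it vanishes unless they coincide, in which case it is the duality pairing. The product of two dual arrows is an even element of a purely odd space, hence zero. For the same reason of parity, the class in $\Hom^1(c_i,c_i)$ annihilates arrows and dual arrows. Therefore $(B,m_2)\cong E(Q,S)$ as $\Z/2$-graded algebras.

The operations $t^{d-2}m_d$ define an $A_\infty$-algebra $B_t$ over $\C[t]$. Its fibre at $t=0$ is $(B,m_2)$. Its fibre at $\lambda\neq0$ is isomorphic to $B$ through $x\mapsto\lambda^{\deg x}x$.

Fix a sequence of mutations, taking $C$ to $C'$. Starting from the objects of $B_t$, perform the same sequence on twisted complexes. That is, at a step in direction $k$, replace $X_j$ with the cone of the evaluation map $\hom(X_k,X_j)\otimes_{\C[t]}X_k\to X_j$ whenever the current quiver has an arrow $k\to j$, and then shift $X_k$. Call the final objects $X_i'$. For $i\neq j$, consider the complex $\hom(X_i',X_j')$ of finitely generated free $\C[t]$-modules.

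At $\lambda\neq0$, its cohomology has dimension $\gi(c_i',c_j')$, by (F2) and (F1). At $t=0$, the construction depends only on the grading modulo 2, so we may carry it out in $\mathcal D(Q,S)$. By Theorem \ref{ky} and non-degeneracy, the objects $X_i'$ are then shifts of the simple modules of the mutated QP, whose quiver is $Q(C')$. So the cohomology at $t=0$ has dimension $|\langle c_i',c_j'\rangle|$. Upper semicontinuity gives $\gi(c_i',c_j')\leq|\langle c_i',c_j'\rangle|$, and the opposite inequality always holds.
\end{proof}

As in \cite{LF} and \cite{CG}, we verify non-degeneracy by proving rigidity, and we prove rigidity by moving cycles towards the boundary.

\begin{prop}\label{rigid}
Let $D$ be a scannable divide. The potential $S(D)=S(C(D))$ is a signed sum of the triangular faces of $Q(D)$, and $(Q(D),S(D))$ is rigid.
\end{prop}

\begin{proof}
All crossings between two given curves have the same sign. So $C(D)$ is tripartite, and two lifts of its curves to the universal cover cross at most once. Immersed triangles thus correspond to triples of pairwise crossing lifts, up to deck transformations. Such a triple determines three pairwise intersecting lines in the universal cover of $G$. This cover is a tree, so the three lines have a common vertex. Conversely, each vertex of $G$ lying on three bounded faces gives one triple. This proves the first assertion.

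Number the nodes $1,\ldots,s$ from left to right, and let $\rho(v)$ be the number of the node $v$. For a region $v$, put $\rho(v)=p-\frac12$ if it ends on the right at the $p$-th node, and $\rho(v)=s+1$ if it ends at a U-turn. The right U-turns lie in non-adjacent rows, so adjacent vertices of $Q(D)$ have different values of $\rho$. Given a cycle, choose a subpath $u\to v\to u'$ with $\rho(v)$ minimal. Then $\rho(u),\rho(u')>\rho(v)$, and $u,v,u'$ lie in three different parts.

\begin{case}
The vertex $v$ is a node. Then one of $u,u'$ is the region to the right of $v$, and the other lies above or below $v$. The three vertices form a face, whose third arrow $a$ crosses an edge of $D$ leaving $v$ to the right. The other face containing $a$ has as third vertex the node $v'$ at the right end of this edge.
\end{case}

\begin{case}
The vertex $v$ is a region. Since $\rho(v)<s+1$, it ends at a node $w$. One of $u,u'$ is $w$, and the other is the region above or below $w$. Again the three vertices form a face. If its third arrow $a$ lies on a second triangular face, the third vertex of that face is the region $v'$ to the right of $w$.
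\end{case}

In both cases $\rho(v')>\rho(v)$. Modulo $\partial_aS(D)$, the subpath either vanishes or equals $\pm(u\to v'\to u')$. This substitution preserves the length of the cycle and increases the sum of $\rho$ along it. It can be repeated only finitely many times, so the cycle is cyclically equivalent to an element of $J(S(D))$.
\end{proof}

\begin{obs}\label{gauge}
Assign integers to the arrows of $Q(D)$ so that their sum on each triangular face is 1. These faces generate the first homology of the plane graph $Q(D)$. Hence, up to a coboundary, the assignment is $1$ on the arrows $I_2\to I_0$ and $0$ on the others.

This applies to the Floer degrees of the arrows. After shifting the curves, the directed algebra of $C(D)$ is therefore an ordinary algebra $\Lambda(D)$, concentrated in degree zero. It has finite global dimension because it is directed.
\end{obs}

\section{Full twists: uniqueness of realizations}\label{secfull}

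A \emph{realization} of a connected quiver $Q$ is a totally coherent system $C$ with $Q(C)=Q$, on any surface. Put its curves in minimal position. The \emph{support} $F(C)$ is a regular neighbourhood of their union, together with all complementary disks. Up to isotopy it is the smallest essential subsurface containing the curves, so it is unchanged by mutation.

\begin{defi}
A connected quiver with $n$ vertices is \emph{determining} if:
\begin{itemize}
\item every realization satisfies $b_1(F(C))=n$;
\item for any two realizations there is an orientation-preserving homeomorphism $F(C)\to F(C')$ that takes each $c_i$ to $c_i'$, up to isotopy and reversal.
\end{itemize}
\end{defi}

This property depends only on the mutation class. Indeed, a homeomorphism that matches $\mu_kC$ with $\mu_kC'$ also matches $\mu_k^2C=\tau_{c_k}(C)$ with $\mu_k^2C'=\tau_{c_k'}(C')$.

\begin{ex}\label{trees}
Quivers of types $A_n$ and $D_4$ are determining. A regular neighbourhood of the curves is a plumbing of annuli, and no complementary disk can occur because the homology classes are independent. The only choice in the plumbing is the cyclic order of the three crossings on the central curve of $D_4$. Reversing all the curves exchanges the two orders.

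On the other hand, the star with four arrows leaving its centre is not determining. By Theorem \ref{mutation}, every cyclic order of the four crossings gives a realization.
\end{ex}

\begin{lema}\label{leaf}
Let $e$ be a vertex of $Q$ incident to exactly one arrow, and let $j$ be its neighbour. If $Q\setminus\{e\}$ is determining and $Q\setminus\{e,j\}$ is non-empty and connected, then $Q$ is determining.
\end{lema}

\begin{proof}
Let $C$ be a realization of $Q$, with $n$ curves. Let $F$ and $F_0$ be the supports of the subsystems obtained by removing $c_e$, and by removing both $c_e$ and $c_j$. We place $F_0$ in the interior of $F$. By hypothesis $b_1(F)=n-1$, and by independence $b_1(F_0)\geq n-2$.

The curve $c_e$ meets the union of the other curves in a single point. It is not contained in $F$, since $F$ cannot carry $n$ independent classes. Hence $\alpha=c_e\cap F$ is a single arc. This arc is disjoint from $F_0$, and it does not separate $F$ because it crosses $c_j$ once.

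We claim that these two properties determine $\alpha$ up to isotopy in $F$, with endpoints free to slide. The complement of $F_0$ in $F$ has no disk components, and its Euler characteristic is at least $-1$. Each component that meets $\partial F$ also meets $\partial F_0$. If such a component is an annulus, then every arc in it with ends on $\partial F$ separates $F$. So all arcs with the two properties lie in one component $P$, which is a pair of pants.

An essential arc in $P$ is determined by the boundary circles containing its ends. If only one boundary circle of $P$ lies in $\partial F$, the claim follows. If two do, an arc with both ends on the same circle separates $F$, so $\alpha$ joins the two circles. The claim follows again.

Attach to $F$ a band along $c_e\setminus\alpha$. The resulting surface has $b_1=n$. By independence, none of its boundary circles bounds a complementary disk, so it is $F(C)$. Now let $C'$ be a second realization. The homeomorphism $F\to F'$ given by the hypothesis takes $F_0$ to $F_0'$ up to isotopy. By the claim we may arrange that it takes $\alpha$ to $\alpha'$. It then extends over the bands and takes $c_e$ to $c_e'$.
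\end{proof}

\begin{teo}\label{fulltwist}
For $m\geq2$ and any positive word $\gamma$, the quiver $Q(\Delta_m^2\gamma)$ is determining.
\end{teo}

\begin{proof}
Let $u$ be a positive word containing $\sigma_i$. The last brick of $u\sigma_i\sigma_i$ is joined only to the preceding brick of its row, by one arrow. Removing these two bricks in turn gives $Q(u\sigma_i)$ and $Q(u)$. Lemma \ref{leaf} thus says:
\begin{equation}\label{step}
\text{if $Q(u)$ is connected and $Q(u\sigma_i)$ is determining, then so is $Q(u\sigma_i\sigma_i)$.}
\end{equation}
For $m\geq3$, the quiver $Q(u)$ is connected provided that, for every $k\leq m-2$, the word $u$ has an alternating subsequence of length four in $\sigma_k$ and $\sigma_{k+1}$. Indeed, each row is a path, and such a subsequence forces an arrow between rows $k$ and $k+1$.

We use induction on $m$, and then on the length of $\gamma$. The quivers for $m=2$ have type $A$, and the quiver of $\Delta_3^2=\sigma_1^2\sigma_2\sigma_1^2\sigma_2$ has type $D_4$. Example \ref{trees} covers these cases.

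Let $m\geq3$, and suppose that $Q(\Delta_m^2\gamma)$ is determining. Given $i$, centrality allows us to write $\Delta_m^2\gamma$ as $\gamma$ followed by a cyclic rotation of $(\sigma_1\cdots\sigma_{m-1})^m$ that ends in $\sigma_i$. Call this word $u\sigma_i$. Then $Q(u)$ is connected, and \eqref{step} shows that $Q(\Delta_m^2\gamma\sigma_i)$ is determining.

It remains to treat $\Delta_m^2$ for $m\geq4$. We have
\[
\Delta_m^2=\Delta_{m-1}^2\,\sigma_{m-1}\cdots\sigma_1\sigma_1\cdots\sigma_{m-1}\sim u\sigma_1\sigma_1,\qquad
u=\sigma_2\cdots\sigma_{m-1}\,\Delta_{m-1}^2\,\sigma_{m-1}\cdots\sigma_2.
\]
The quiver $Q(u)$ is connected. The factor $\Delta_{m-1}^2$ supplies the required subsequences for $k\leq m-3$, and $u$ contains $\sigma_{m-2},\sigma_{m-1},\sigma_{m-2},\sigma_{m-1}$ because $m-2\geq2$. Moreover,
\[
u\sigma_1\sim\Delta_{m-1}^2\,\sigma_{m-1}\cdots\sigma_2\sigma_1\sigma_2\cdots\sigma_{m-1}
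=\Delta_{m-1}^2\,\sigma_1\cdots\sigma_{m-2}\sigma_{m-1}\sigma_{m-2}\cdots\sigma_1.
\]
In the last word $\sigma_{m-1}$ occurs only once, so deleting it does not change the quiver. By induction on $m$, the quiver $Q(u\sigma_1)$ is determining. Now \eqref{step} completes the proof.
\end{proof}

\begin{obs}
Baader, Lewark and Liechti \cite{BLL} recover a prime positive braid link from its linking graph together with a plane embedding. In Theorem \ref{fulltwist} no embedding is given, and the realizations are not assumed to come from braids.
\end{obs}

The divides in the next proposition come from Gusein-Zade's construction with Chebyshev polynomials \cite{GZ}; compare also \cite{CP}. We include the argument in order to locate the full twist.

\begin{prop}\label{chebyshev}
Every topological type of multiplicity $m$ has a representative $f$ and a scannable divide $D$ as in Theorem \ref{acampo}, with $\beta(D)\sim\Delta_m^2\gamma$ for some positive word $\gamma$.
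\end{prop}

\begin{proof}
Choose a representative with real branches \cite{GZ,BK}, none of them tangent to the $y$-axis. Parametrize the $\nu$ branches by $x=\epsilon_jz^{n_j}$, $y=\varphi_j(z)$, where $\epsilon_j=\pm1$ and $\sum n_j=m$. We may assume that $\varphi_j$ is a real polynomial, of order at least $n_j$.

Fix a small $\eta>0$, and let $y_1(\theta),\ldots,y_m(\theta)$ be the roots of $f(\eta e^{i\theta},y)$. Each difference $y_a-y_b$ has a leading term $cx^q$ with $q\geq1$, so its argument has positive derivative. Projection to the real parts therefore presents the braid of the roots with positive crossings only. Their number is the order of the discriminant of $f$ with respect to $y$. By the formulas of Teissier and Milnor \cite{Wa}, this order is $2\delta(f)+m-\nu$.

Fix a small generic base point $\theta_0>0$, and put $\tilde y_a=e^{-i(\theta-\theta_0)}y_a$. If $q>1$, the argument of $\tilde y_a-\tilde y_b$ still increases. If $q=1$, then $c$ is real, and the real part of $\tilde y_a-\tilde y_b$ never vanishes. So the $\tilde y_a$ form a positive braid $\gamma$, and the braid of the roots is $\Delta_m^2\gamma$.

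Let $P_k(u,t)$ be the real polynomial defined by $P_k(z+t/z,t)=z^k+(t/z)^k$, so that $P_k(u,0)=u^k$. Deform the $j$-th branch by replacing each $z^k$ with $P_k(u,\eta^{2/n_j})$. When $\epsilon_jz^{n_j}=\eta e^{i\theta}$, the parameter $u=z+\bar z$ gives the point
\[
x=2\eta\cos\theta,\qquad y=2\operatorname{Re}\varphi_j(z).
\]
Over $|x|\leq2\eta$, the deformed curve is thus the half $0\leq\theta\leq\pi$ of our braid diagram. The other half is its mirror image.

Perturb the real polynomials $\varphi_j$ slightly. This keeps the crossings positive and does not change the braid. For a generic perturbation there are no triple points, and the only crossings at $\theta=0,\pi$ come from pairs $z\neq\bar z$. There are $\sum(n_j-1)=m-\nu$ such pairs, and they give the U-turns of the deformed curve. We obtain a scannable divide $D$, and $\beta(D)$ is a cyclic rotation of the word of the braid diagram. Half of the remaining $2\delta(f)$ crossings are nodes of $D$, as Theorem \ref{acampo} requires.
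\end{proof}

\section{Recovering the singularity: categories and Milnor fibres}\label{secmain}

Throughout this section, $f$ and $f'$ are plane curve singularities, and $D$ and $D'$ are divides given by Proposition \ref{chebyshev} for their topological types. Write $\Sigma=\Sigma(D)$, $C(D)=(c_1,\ldots,c_n)$, $\Lambda=\Lambda(D)$ and $\Lambda'=\Lambda(D')$. Then $\FS(f)=D^b(\Lambda)$ and $\FS(f')=D^b(\Lambda')$. The inclusion of the directed algebra induces a functor $\Phi:D^b(\Lambda)\to\W(\Sigma)$, which sends the indecomposable projectives to the curves $c_i$.

The second part of the next lemma is an instance of the factorization of spherical twists in \cite{HS}.

\begin{lema}\label{functor}
Let $X_1,\ldots,X_n$ be a full exceptional collection in $D^b(\Lambda)$, and put $Y_i=\Phi X_i$.
\begin{enumerate}
\item We have $\Hom^*(Y_i,Y_i)\cong H^*(S^1)$. For $i<j$, the functor $\Phi$ gives an isomorphism $\Hom^*(X_i,X_j)\cong\Hom^*(Y_i,Y_j)$.
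\item For each arc $Z$, the object $T_{Y_1}\cdots T_{Y_n}Z$ is independent of the collection.
\end{enumerate}
\end{lema}

\begin{proof}
Let $B$ be the endomorphism $A_\infty$-algebra of the $c_i$. By (F1) and Remark \ref{gauge}, the $\Lambda$-bimodule $B/\Lambda$ has cohomology $\Lambda^\vee$, all in degree one. Hence it is quasi-isomorphic to $\Lambda^\vee[-1]$. For $X,X'\in D^b(\Lambda)$ we obtain a long exact sequence
\begin{equation}\label{les}
\cdots\to\Hom^p(X,X')\to\Hom^p(\Phi X,\Phi X')\to\Hom^{1-p}(X',X)^\vee\to\cdots,
\end{equation}
which gives (1).

Let $M\in D^b(\Lambda)$ represent the functor $\Hom(\Phi(-),Z)$. The collection gives a filtration $0=M_n\to\cdots\to M_0=M$ such that
\[
M_k\in\langle X_{k+1},\ldots,X_n\rangle,\qquad M_{k-1}/M_k=\Hom^*(X_k,M/M_k)\otimes X_k,
\]
where the map $M_{k-1}/M_k\to M/M_k$ is evaluation. Put $Z_k=\Cone(\Phi M_k\to Z)$. Since $\Hom^*(M_k,X_k)=0$, the sequence \eqref{les} shows that $\Phi$ is bijective on $\Hom^*(X_k,M_k)$. The five lemma gives $\Hom^*(X_k,M/M_k)\cong\Hom^*(Y_k,Z_k)$, and the octahedral axiom then gives $Z_{k-1}\cong T_{Y_k}Z_k$. So the object in (2) is $\Cone(\Phi M\to Z)$.
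\end{proof}

\begin{teo}\label{torelli}
The categories $\FS(f)$ and $\FS(f')$ are triangle equivalent if and only if $f$ and $f'$ have the same topological type.
\end{teo}

\begin{proof}
Germs of the same type have Hurwitz equivalent distinguished systems, hence equivalent categories. Conversely, an equivalence provides a full exceptional collection $X_1,\ldots,X_n$ in $D^b(\Lambda)$ with graded endomorphism algebra $\Lambda'$. We order it like $C(D')$.

The functor $\Phi$ induces an isomorphism $K_0(\Lambda)\to H_1(\Sigma;\Z)$, so the classes of the objects $Y_i=\Phi X_i$ form a basis. By Lemma \ref{functor}(1) and (F3), each $Y_i$ is a graded simple closed curve $d_i$ with a rank one local system. Since the classes $[d_i]$ form a basis, these local systems are restrictions of a single local system $\xi$ on $\Sigma$. Tensoring with $\xi^{-1}$ is an autoequivalence of $\W(\Sigma)$ that preserves underlying curves and arcs. Hence the directed algebra of $(d_1,\ldots,d_n)$ is $\Lambda'$.

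Undo on the $d_i$ the shifts that were applied to $C(D')$ in Remark \ref{gauge}. By (F1), the resulting oriented curves form a tripartite system with quiver $Q(D')$. Its potential is right-equivalent to $S(D')$. By Proposition \ref{rigid} and Theorems \ref{dwz} and \ref{mutation}, both $(d_i)$ and $C(D')$ are realizations of $Q(D')$. This quiver is determining, by Lemma \ref{dividelemma}(1), Proposition \ref{chebyshev} and Theorem \ref{fulltwist}.

The support $F$ of $(d_i)$ therefore has $b_1(F)=n=b_1(\Sigma)$, so its complement consists of annuli. None of them has both ends on $F$, because $H_1(F)\to H_1(\Sigma)$ is injective and $\Sigma$ is not closed. Thus they are collars of $\partial\Sigma$. The same holds for the support of $C(D')$. We obtain an orientation-preserving homeomorphism $\Sigma(D')\to\Sigma$ that conjugates the monodromy of $f'$ to $\tau_{d_1}\cdots\tau_{d_n}$.

Finally, by Lemma \ref{functor}(2), (F2) and (F3), the mapping classes $\tau_{d_1}\cdots\tau_{d_n}$ and $\tau_{c_1}\cdots\tau_{c_n}$ act in the same way on all arcs, relative to the stops. They are therefore equal relative to $\partial\Sigma$. So $f$ and $f'$ have isomorphic open books, and hence the same topological type.
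\end{proof}

We now pass to Milnor fibres. Fix $N\geq3$, and let $L_1,\ldots,L_n\subset V_N(f)$ be the spheres obtained from $C(D)$ by $N-1$ suspensions.

\begin{lema}\label{generation}
The spheres $L_i$ generate $\F(V_N(f))$.
\end{lema}

\begin{proof}
Let $l,b,r$ be the words defining $D$. Choose a positive word $b'$ such that $lbrb'=\Delta_m^k$ for some $k$. Let $D^+$ be the scannable divide without U-turns whose nodes are given by the word $lbrb'$. Then $\Sigma\subset\Sigma(D^+)$, and $C(D)$ is a subsequence of $C(D^+)$.

Consider $h=\prod_{a=1}^m(y-ax^k)$. Deform $x^k$ to a polynomial with $k$ distinct real roots, and then perturb the resulting $m$-fold points. This gives a divide for $h$ whose nodes form a word for $\Delta_m^k$. By Theorem \ref{acampo} and Lemma \ref{dividelemma}(2), $C(D^+)$ is a distinguished system for $h$. The polynomial $h+\sum z_j^2$ is weighted homogeneous, and its weights add up to more than one. By Theorems \ref{suspension} and \ref{homogeneous}, the suspended spheres $L_v$, for $v$ a vertex of $Q(D^+)$, split-generate $\F(V_N(h))$.

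Their endomorphism algebra is $\Lambda(D^+)\oplus\Lambda(D^+)^\vee[-N]$. Replace $L_v$ by $L_v[-a]$ for $v\in I_a$. Apart from multiples of the identities, all morphisms then have degree $1$, $2$, $N-2$, $N-1$ or $N$, and these numbers are positive. It follows that $\F(V_N(h))$ has a bounded t-structure whose heart has finite length and has the $L_v$ as its simple objects \cite{Sc}.

View $V_N(h)$ as the total space of the last suspension. For each $v$, let $\Theta_v$ be the thimble over the ray that leaves one of the two corresponding critical values radially outwards. It meets $L_v$ transversely in one point and is disjoint from the other spheres. So, up to shift, $HF^*(\Theta_v,-)$ is t-exact, and on the heart it counts the composition factors isomorphic to $L_v$.

The suspension of a subdomain with a subsequence of the spheres embeds exactly in the whole suspension, over a neighbourhood of the segments of that subsequence. By induction, a Liouville domain with completion $V_N(f)$ embeds exactly in $V_N(h)$, compatibly with the spheres. Its image misses $\Theta_v$ whenever $v$ is not a vertex of $Q(D)$.

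The Liouville flow moves any closed exact Lagrangian brane of $V_N(f)$ into this domain. Its cohomology objects then have composition factors only among $L_1,\ldots,L_n$. The lemma follows, because the embedding induces a fully faithful functor.
\end{proof}

By Theorem \ref{suspension} and Lemma \ref{generation}, $\F(V_N(f))$ is the category of perfect dg modules over $E=\Lambda\oplus\Lambda^\vee[-N]$. Define $E'$ in the same way from $\Lambda'$.

\begin{lema}\label{weights}
If the categories of perfect dg modules over $E$ and $E'$ are quasi-equivalent, then $D^b(\Lambda)\simeq D^b(\Lambda')$.
\end{lema}

\begin{proof}
Give $E$ a second grading, the \emph{weight}, with $\Lambda$ in weight 0 and $\Lambda^\vee$ in weight 1. Let $\mathcal D$ be the derived category of weight-graded dg modules. Let $\mathcal P\subset\mathcal D_{\rm fd}\subset\mathcal D$ consist of the perfect modules and of the modules with finite-dimensional total cohomology. The Serre functor $\mathbb S$ of $\mathcal P$ acts on objects by shifting the weight by 1 and the degree by $N$.

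The objects $\mathbb S^pL_i$, $p\in\Z$, are compact generators of $\mathcal D$ with morphisms only in degree zero. They form the repetitive category $\widehat\Lambda$ of $\Lambda$. Since $\Lambda$ has finite global dimension, Happel's theorem \cite{Ha} identifies $D^b(\Lambda)$ with the stable category of finite-dimensional $\widehat\Lambda$-modules. Therefore
\begin{equation}\label{happel}
\mathcal D_{\rm fd}/\mathcal P\simeq D^b(\operatorname{mod}\widehat\Lambda)/K^b(\operatorname{proj}\widehat\Lambda)\simeq D^b(\Lambda).
\end{equation}

By hypothesis there are perfect $E$-modules $Y_i$ that split-generate and have graded endomorphism algebra $E'$. They satisfy $\Hom^0(Y_i,Y_i)=\C$ and $\Hom^1(Y_i,Y_i)=0$. A perfect module with these two properties, over a finite-dimensional algebra with a $\C^*$-action, is quasi-isomorphic to an equivariant one \cite[Section 2]{Se12}. So we may lift the $Y_i$ to $\mathcal P$, and $E'$ acquires a weight grading.

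The quiver $Q(D')$ has no multiple arrows, so each of its arrows is homogeneous. The product of the arrows of a triangular face is a non-zero element of some $\Hom^N(Y_i,Y_i)$, and this space has weight 1 by Serre duality. By Remark \ref{gauge}, we can shift the weights of the $Y_i$ so that the arrows $I_2\to I_0$ have weight 1 and the others have weight 0. Then $\Lambda'\subset E'$ has weight 0, and its dual has weight 1.

It follows that the objects $\mathbb S^pY_i$ have morphisms only in degree zero and form the repetitive category of $\Lambda'$. They are compact generators of $\mathcal D$, because the $Y_i$ split-generate after forgetting weights. For the same reason, a module lies in $\mathcal D_{\rm fd}$ if and only if the morphisms to it from all the $\mathbb S^pY_i$ have finite total dimension. So \eqref{happel} also holds with $\Lambda'$ in place of $\Lambda$.
\end{proof}

\begin{teo}\label{milnor}
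For plane curve singularities $f,f'$ and any $N\geq3$, the following are equivalent:
\begin{enumerate}
\item $f$ and $f'$ have the same topological type;
\item $V_N(f)$ and $V_N(f')$ are symplectomorphic;
\item $\F(V_N(f))$ and $\F(V_N(f'))$ are quasi-equivalent.
\end{enumerate}
In particular, two isolated hypersurface singularities of corank at most two in $N+1$ variables, with symplectomorphic completed Milnor fibres, are joined by a deformation with constant Milnor number.
\end{teo}

\begin{proof}
If (1) holds, both Milnor fibres are iterated suspensions of the same curve system, which gives (2). These manifolds are simply connected, so a symplectomorphism is exact and respects gradings. Thus (2) implies (3). Finally, (3) implies (1) by Lemmas \ref{generation} and \ref{weights} and Theorem \ref{torelli}.
\end{proof}

The symplectic structure cannot be replaced by the embedded topology of the singularity.

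\begin{coro}
In every number of variables greater than three, there are topologically equivalent isolated hypersurface singularities whose completed Milnor fibres are diffeomorphic but not symplectomorphic.
\end{coro}

\begin{proof}
By \cite{DM}, there are plane curve singularities $f,f'$ of different topological types with isomorphic integral Seifert forms. Adding squares changes the Seifert form only by a sign. In four or more variables, the Seifert form determines the link together with its Milnor fibration \cite{Du}. Now apply Theorem \ref{milnor}.
\end{proof}

\begin{obs}
Theorem \ref{milnor} is false for $N=1$, where the completed Milnor fibre depends only on its genus and its number of ends. Our proof does not cover $N=2$, since the description by a trivial extension requires two suspensions. Nor does it apply in corank three or more.
\end{obs}

\end{document}
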